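\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\ \rule{2mm}{2mm}\medskip}
\newenvironment{pfn}[1]{\noindent{\sc Proof of #1}.\enspace}{\ \rule{2mm}{2mm}\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\E}{{\bf E}}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\id}{{\rm id}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\meas}{{\rm meas}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cI}{{\cal I}}

\begin{document}

\title{{\bf Invariant tori below the classical regularity:
a KAM theorem with optimal exponent}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

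{\bf Abstract:}
We consider exact symplectic twist maps in dimension $2d$ whose generating
function is a $C^r$-small perturbation of an analytic integrable one.
We prove that invariant tori fill most of the phase space as soon as
$r>3d/2+2$. The known theorems require $r>2d+2$, which is the right condition
for a prescribed frequency. We choose the frequencies according to the
perturbation, so that its Melnikov sums have square root cancellation up to the
ergodization time. We also prove that the exponent $3d/2+2$ cannot be lowered.
For area preserving maps of the annulus the critical class is therefore
$C^{5/2}$, rather than $C^3$.
\\[2mm]
Keywords: KAM theory, finite differentiability, twist maps, variational methods,
ergodization time
\\[1mm]
AMS subject classification: 37J40, 37E40, 70H08.

\section{Introduction and main results}

The persistence of invariant tori does not require analyticity. Moser \cite{Mo}
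proved it for twist maps of the annulus of class $C^{333}$, and since then it has
been asked how many derivatives are really needed. The question has two forms.
One may prescribe a Diophantine frequency and ask whether its torus survives.
Or one may ask, as in the usual statement of the KAM theorem, whether the
surviving tori fill most of the phase space. The critical exponent for the first
question is known. In this paper we find the critical exponent for the second,
and it turns out to be smaller.

Let $\Omega\subset\R^d$ be compact and let $L$ be real analytic near $\Omega$,
with $\det D^2L\neq0$. We consider the generating functions
\begin{equation}\label{gen}
h(x,x')=L(x'-x)+f(x,x'),\qquad f(x+k,x'+k)=f(x,x')\quad\forall k\in\Z^d,
\end{equation}
where $f\in C^r(\R^{2d})$ is small and $r$ is a real number. The orbits are the
critical sequences of the action $\sum_t h(x_t,x_{t+1})$, that is the solutions of
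\begin{equation}\label{EL}
\partial_2h(x_{t-1},x_t)+\partial_1h(x_t,x_{t+1})=0.
\end{equation}
With the momentum $p_t=-\partial_1h(x_t,x_{t+1})$ this defines an exact symplectic
twist map of class $C^{r-1}$. We use $x_t\in\T^d=\R^d/\Z^d$ and $v_t=x_{t+1}-x_t$
as coordinates in phase space. Hamiltonian flows with $n$ degrees of freedom
correspond, through Poincar\'e maps on energy levels, to $d=n-1$, and we translate
the results on flows accordingly.

For a prescribed frequency the critical value is $r=2d+2$. Persistence above this
value was proved by Herman \cite{H1} for $d=1$ and by Salamon \cite{S} for flows.
Destruction below it was proved by Herman \cite{H1} for $d=1$ and by Cheng and
Wang \cite{CW} for flows. Refinements near the endpoint, for these systems or for
vector fields on a torus, are given in \cite{H2}, \cite{Al}, \cite{P2} and
\cite{Pa}. They all concern a prescribed frequency.

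Regarding the measure of the tori, P\"oschel \cite{P1} obtained a set of large
measure under a stronger smoothness assumption. The best results we know are those
of Bounemoura \cite{Bo} and Koudjinan \cite{K}, which need $r>2d+2$. In the
opposite direction, Herman \cite{H1}, \cite{H4} destroyed all the invariant
Lagrangian graphs for $r<d+2$. To our knowledge, for $d+2\le r<2d+2$ it was not
known whether even one torus must survive. In the annulus this is the range of
maps between $C^2$ and $C^3$.

Our first theorem gives persistence in the upper half of this range.

\begin{theorem}\label{thm:main}
Let $r>3d/2+2$. For every $\delta>0$ there is $\varepsilon_0>0$ such that the
following holds whenever $\|f\|_{C^r}\le\varepsilon_0$. There is a compact set
$\Omega_f\subset\Omega$ of Diophantine vectors, with
$\meas(\Omega\setminus\Omega_f)\le\delta$, and for each $\om\in\Omega_f$ there is
a $C^1$ diffeomorphism $u_\om$ of $\T^d$, with $\|u_\om-\id\|_{C^1}\le\delta$,
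such that $x_t=u_\om(\theta+t\om)$ solves (\ref{EL}) for all $\theta$.
The invariant tori
$$
{\cal T}_\om=\big\{\big(u_\om(\theta),\,u_\om(\theta+\om)-u_\om(\theta)\big)\ :\
\theta\in\T^d\big\}
$$
are Lagrangian graphs, and they cover $\T^d\times\Omega$ up to a set of measure
at most $\delta$.
\end{theorem}

No convexity of $L$ is assumed. The set $\Omega_f$ depends on $f$, and the
examples with a prescribed frequency recalled above explain why it must.

Our second theorem shows that the exponent is optimal, already for potentials.
An orbit is called minimizing if each of its finite segments minimizes the action
with fixed endpoints. For the maps below, every orbit on an invariant Lagrangian
graph is minimizing, see \cite{H3}, \cite{MMS}.

\begin{theorem}\label{thm:opt}
Let $0\le r<3d/2+2$. For every $\delta>0$ there is $V\in C^\infty(\T^d)$, with
$\|V\|_{C^r}\le\delta$, such that for
$$
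h(x,x')=\tfrac12(x'-x)\cdot(x'-x)+V(x)
$$
the initial data $(x,v)\in\T^d\times[0,1]^d$ of minimizing orbits form a set of
measure at most $\delta$. In particular all the invariant Lagrangian graphs
together cover at most this measure.
\end{theorem}

For $d=1$ the two theorems say that invariant curves fill most of the annulus
under small exact perturbations of class $C^{5/2+\epsilon}$ of the map, and that
this is false in class $C^{5/2-\epsilon}$. Two questions remain open: the endpoint
$r=3d/2+2$, and the survival of at least one torus for $d+2\le r\le3d/2+2$.
\\[2mm]
\indent
The idea behind both proofs comes from the work of Berti, Biasco and Bolle
\cite{BBB} on Arnold diffusion, which develops an approach of Bessi \cite{Bs}.
These authors cut an orbit into transitions so short that, during each of them,
the orbit can be replaced by an unperturbed one. The action then reduces to a
Melnikov function plus a kinetic term $|\Delta c|^2/T$, where $\Delta c$ is a
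displacement and $T$ is the transition time. The value of $T$ is dictated by the
ergodization time of the torus. We use none of their theorems, but we make the
same comparison at a small spatial scale.

Heuristically, the part of $f$ with wavelength $1/K$ has size $K^{-r}$. Moving an
orbit by one wavelength during a time $T$ costs $K^{-2}/T$. The relevant times go
up to the ergodization time at precision $1/K$, which is about $K^d$ for a typical
frequency, see \cite{BGW} and Section 4 of \cite{BBB}. In the worst case the
Melnikov sum of length $T$ has size $K^{-r}T$, and the comparison at $T=K^d$ gives
$r=2d+2$. For most frequencies it has size $K^{-r}\sqrt T$, and the comparison
gives $r=3d/2+2$.

The main difficulty is to prove this square root cancellation along the {\it
perturbed} orbits. The long waves of $f$ displace these orbits by many short
wavelengths, in a way that depends on the frequency. We therefore choose the
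frequency one digit at a time. When it is known up to $\ell$, the orbits are known
up to one wavelength during a transition of length $1/(K\ell)$. We measure the
Melnikov averages over such transitions by a quantity which does not feel this
uncertainty (Lemma \ref{lem:N}). Each new digit reduces it, on average, by the
expected factor (Lemma \ref{lem:av}), up to a constant which does not depend on
the base. With a large base these constants cost an arbitrarily small power of $K$.

Several other ingredients are classical. The Newton step is a variant of the
Lagrangian scheme of Salamon and Zehnder \cite{SZ} and Levi and Moser \cite{LM}.
It is combined with analytic smoothing as in \cite{S}. The computation in Lemma
\ref{lem:av} is the one behind the velocity averaging lemmas \cite{GLPS}.
Detecting the absence of tori by the second variation is the method of converse
KAM theory \cite{MMS}.
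\\[2mm]
\indent
Section 2 describes the variational setting and the Newton step. Section 3 is
devoted to the Melnikov averages. In Section 4 we select the frequencies, and in
Section 5 we obtain the tori. Theorem \ref{thm:opt} is proved in Section 6, which
is independent of Sections 2--5. The Appendix contains the proof of the Newton step.
\\[2mm]
\indent
{\bf Notations:}
We use the maximum norm on ${\bf C}^d$, except for Fourier indices, for which
$|k|=\sum|k_i|$. We write $|t|_\T={\rm dist}(t,\Z)$ and $R_\om(\theta)=\theta+\om$.
The mean over $\T^d$ is $\langle\cdot\rangle$, and
$\phi^\pm=\phi(\cdot\pm\om)$. The supremum norm on the complex strip
$\T^d_\s=\{|{\rm Im}\,\theta|<\s\}$ is $\|\cdot\|_\s$, and on $\T^d$ it is
$\|\cdot\|_0$. Holomorphic functions are real on real arguments. Diffeomorphisms
are identified with lifts which differ from the identity by a periodic map.
Constants $c_d$ depend only on $d$. In Sections 2--5 and 7, constants $C$, also
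those implicit in $O(\cdot)$, may depend on $L,\Omega,r$ and on the parameters
$\tau,\gamma,\ka,Q$ introduced below, but on nothing else.

\section{The variational setting and the change of frequency}

For $\tau>d$ and $\gamma>0$ let
$$
\cD=\big\{\om\in\Omega\ :\ |k\cdot\om|_\T\ge\gamma|k|^{-\tau}\quad
\forall k\in\Z^d\setminus\{0\}\big\}.
$$
The measure of $\Omega\setminus\cD$ tends to zero with $\gamma$. We recall
R\"ussmann's estimate \cite{R}, together with the counting bound on which it rests.

\begin{lemma}\label{lem:sd}
Let $\om\in\cD$.

$(i)$ For $K\ge1$ and $t>0$, the number of $k$ with $0<|k|\le K$ and
$|k\cdot\om|_\T\le t$ is at most $CK^\tau t$.

$(ii)$ If $\langle\phi\rangle=0$, the zero mean solution of $\chi-\chi^-=\phi$, or
of $\chi^+-\chi=\phi$, satisfies $\|\chi\|_{\s-s}\le Cs^{-\tau}\|\phi\|_\s$ for
$0<s<\s\le1$.
\end{lemma}

\begin{pf}
The points $k\cdot\om$ mod $1$ with $|k|\le K$, including $0$, have mutual
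distances at least $\gamma(2K)^{-\tau}$. This gives $(i)$, and also
$\sum_{0<|k|\le K}|k\cdot\om|_\T^{-2}\le CK^{2\tau}$. Hence
$\sum_{k\ne0}e^{-4\pi|k|s}|k\cdot\om|_\T^{-2}\le Cs^{-2\tau}$. Parseval's identity
on shifted tori gives $\sum|\hat\phi_k|^2e^{4\pi|k|\s}\le2^d\|\phi\|_\s^2$.
Now $(ii)$ follows from the Cauchy--Schwarz inequality.
\end{pf}

Given an analytic generating function $h$, an analytic diffeomorphism $u$ and
$\om\in\cD$, set $\Lambda(\theta,\theta')=h(u(\theta),u(\theta'))$ and
$$
G=\Lambda(\theta,\theta+\om),\qquad
\beta=\partial_2\Lambda(\theta,\theta+\om),\qquad
a_{ij}=-\partial_{\theta_i}\partial_{\theta'_j}\Lambda(\theta,\theta+\om).
$$
The sequences $u(\theta+t\om)$ are orbits if and only if
$$
E:=\partial_1\Lambda(\theta,\theta+\om)+\partial_2\Lambda(\theta-\om,\theta)
=\nabla G-\beta+\beta^-
$$
vanishes. Since $\langle E\rangle=0$, there is a unique $\zeta=\zeta(h,u,\om)$
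with zero mean such that $\zeta-\zeta^-=E$. It is linear in $h$, and
\begin{equation}\label{zeta}
\zeta=\nabla\chi-\beta+\langle\beta\rangle,\qquad\hbox{where}\quad
\chi-\chi^-=G-\langle G\rangle.
\end{equation}
We measure the error by $\zeta$. It is an error on the momentum, and it can be
much smaller than what Lemma \ref{lem:sd} would give in terms of $E$.
Taking the curl in (\ref{zeta}) we find
\begin{equation}\label{curl}
a_{ij}-a_{ji}=\partial_i\zeta_j-\partial_j\zeta_i .
\end{equation}
We also define a diffeomorphism $g=g(u,\om)$ and a matrix function $M=M(h,u,\om)$ by
$$
g=u\circ R_\om\circ u^{-1},\qquad
M\circ u=(Du)^+\,a^{-1}\langle a^{-1}\rangle^{-1}.
$$

\begin{definition}
The pair $(h,u)$ is $(\s,\eta)$-admissible if $u$ is holomorphic on $\T^d_\s$, with
$\|u-\id\|_\s+\|Du-\Id\|_\s\le\eta$, and if $h-L(x'-x)$ is holomorphic for
$|{\rm Im}(x,x')|<2\s$, with derivatives of order at most $3$ bounded there by $\eta$.
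\end{definition}

We always assume that $\s$ and $\eta$ are smaller than a constant depending on $L$
and $\Omega$. For an admissible pair all the above objects are then well defined, and
\begin{equation}\label{near}
\|a-D^2L(\om)\|_\s+\|M-\Id\|_0\le C_0\eta,
\end{equation}
where $C_0\ge1$ depends only on $L$ and $\Omega$. The next lemma reduces the error
and changes the frequency at the same time.

\begin{lemma}\label{lem:newton}
Let $(h,u)$ be $(2s,\eta)$-admissible and let $\om,\om_1\in\cD$. Assume that
$$
|\om_1-\om|\le\ell,\qquad \|\zeta(h,u,\om)\|_{2s}\le\ell,
$$
and that $\lambda:=\ell s^{-\tau-1}$ is smaller than a suitable constant $1/C$.
Then there is a diffeomorphism $u_1$, holomorphic on $\T^d_s$, such that
\begin{align}
&\|u_1-u\|_s+\|Du_1-Du\|_s+\|M(h,u_1,\om_1)-M\|_0\le C\lambda,\label{n1}\\
&\|\zeta(h,u_1,\om_1)\|_s\le C\ell\lambda,\label{n2}\\
&\|g(u_1,\om_1)-g-M(\om_1-\om)\|_0\le
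C\big(\ell\lambda+\|\zeta(h,u,\om)\|_{2s}\big).\label{n3}
\end{align}
\end{lemma}

The proof is postponed to the Appendix.

\section{Melnikov averages}

For a diffeomorphism $g$ of $\T^d$, a function $\phi\in C^1(\T^d)$ and $\ell>0$, we set
\begin{equation}\label{defN}
N_\ell(\phi,g)=\inf\Big\{\|\phi-c-(b\circ g-b)\|_{L^2}+\ell\,\|\nabla b\|_{L^2}\ :\
c\in\R,\ b\in C^1(\T^d)\Big\}.
\end{equation}
This is a $K$-functional in the sense of interpolation theory. Clearly
$N_\ell(\phi,g)\le\|\phi\|_0$. We write $A\approx B$ for $c_d^{-1}B\le A\le c_dB$.

\begin{lemma}\label{lem:N}
$(i)$ For every $\om\in\R^d$,
$$
N_\ell(\phi,R_\om)^2\approx\sum_{k\ne0}|\hat\phi_k|^2\,W_k(\ell,\om),\qquad
W_k(\ell,\om):=\min\Big\{1,\frac{|k|\ell}{|k\cdot\om|_\T}\Big\}^2 .
$$

$(ii)$ If $\|Du-\Id\|_0\le1/2$, then
$N_\ell(\phi\circ u,u^{-1}\circ g\circ u)\approx N_\ell(\phi,g)$.

$(iii)$ If $\|Dg-\Id\|_0\le1/2$ and $\|Dg_1-\Id\|_0\le1/2$, then
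$$
N_\ell(\phi_1,g_1)\le c_d\Big(1+\frac{\|g_1-g\|_0}{\ell}\Big)N_\ell(\phi,g)
+\|\phi_1-\phi\|_0 .
$$
\end{lemma}

\begin{pf}
$(i)$ Up to a factor $2$, $N_\ell^2$ is the infimum of the sum of the squares of
the two terms in (\ref{defN}). Minimizing each Fourier coefficient separately, we
obtain $\sum_{k\neq0}|\hat\phi_k|^2B_k/(A_k+B_k)$, where
$A_k=|e^{2\pi{\rm i}k\cdot\om}-1|^2\approx|k\cdot\om|_\T^2$ and
$B_k\approx\ell^2|k|^2$.

$(ii)$ Replace $b$ by $b\circ u$ and change variables in the integrals.

$(iii)$ The maps $g_t=(1-t)g+tg_1$, $0\le t\le1$, are diffeomorphisms with Jacobian
at least $2^{-d}$. Hence
$$
\|b\circ g_1-b\circ g\|_{L^2}\le
c_d\|g_1-g\|_0\int_0^1\|\nabla b\circ g_t\|_{L^2}\,dt\le
c_d\|g_1-g\|_0\|\nabla b\|_{L^2}.
$$
It is then enough to use the same $b$ and $c$ for $(\phi_1,g_1)$ as for $(\phi,g)$.
\end{pf}

\begin{remark}
The $k$-th harmonic of the Melnikov average $T^{-1}\sum_{t<T}\phi(\theta+t\om)$ is
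at most $|\hat\phi_k|\min\{1,1/(T|k\cdot\om|_\T)\}$. So, by $(i)$, $N_\ell$
corresponds to averaging each harmonic over a transition of length $T=1/(|k|\ell)$.
This is the time in which an error $\ell$ on the velocity produces a displacement
of one wavelength. Property $(iii)$ says that on such transitions an orbit may be
replaced by an approximate one. This is the form that the approximation of
\cite{BBB} takes here.
\end{remark}

The square root cancellation comes from the following estimate.

\begin{lemma}\label{lem:av}
Let $I\subset\R^d$ be a cube of side $\ell$, with edges parallel to the axes.
Let $\om_0\in I$ and $0<\ell'\le\ell$. Then
$$
\frac1{\meas(I)}\int_IN_{\ell'}(\phi,R_\om)^2\,d\om\le
c_d\,\frac{\ell'}{\ell}\,N_\ell(\phi,R_{\om_0})^2+c_d\,\ell^2\|\nabla\phi\|_{L^2}^2 .
$$
\end{lemma}

\begin{pf}
We use Lemma \ref{lem:N}$(i)$. The harmonics with $|k|\ell>1$ contribute at most
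$c_d\ell^2\|\nabla\phi\|^2_{L^2}$. Let $|k|\ell\le1$. We claim that the mean of
$W_k(\ell',\cdot)$ over $I$ is at most $c_d(\ell'/\ell)W_k(\ell,\om_0)$.

If $|k\cdot\om_0|_\T\ge2|k|\ell$, then $|k\cdot\om|_\T\ge|k\cdot\om_0|_\T/2$ on $I$.
Therefore $W_k(\ell',\om)\le4(\ell'/\ell)^2W_k(\ell,\om_0)$.

Otherwise $W_k(\ell,\om_0)\ge1/4$. Choose $i$ with $|k_i|\ge|k|/d$ and integrate
first in $\om_i$. The number $k\cdot\om$ runs over an interval of length
$|k_i|\ell\le1$, and $\int_\T\min\{1,y/|t|_\T\}^2dt\le4y$ for all $y>0$.
So the mean is at most $4|k|\ell'/(|k_i|\ell)\le4d\,\ell'/\ell$.
\end{pf}

\section{The tree of frequencies}

Let $r>3d/2+2$. We fix the parameters in the following order. First we take
$\tau>d$ and $0<\ka<1$ such that
\begin{equation}\label{par}
r\ge\tfrac32\tau+2+8\ka,
\end{equation}
and we put $\nu=\tau+d+1$. For an integer $Q\ge2$ let
$$
\ell_j=Q^{-j},\qquad \s_j=\ell_j^{1/(\tau+1+3\ka)},\qquad \rho=\s_j/\s_{j+1}.
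$$
The ratio $\rho$ does not depend on $j$. We choose $Q$ so large that
\begin{equation}\label{rho}
\rho\ge4\pi\nu/\ka,\qquad \rho^\ka\ge2C_1,
\end{equation}
where $C_1\ge1$ is the constant in (\ref{rec}) below, which depends only on $d$.
Next we take $\eta$ small, with $C_0\eta\le1/Q$, and then $\gamma$ such that
$\meas(\Omega\setminus\cD)\le\eta$. Then we take a large integer $j_0$. It is
chosen so that the finitely many inequalities of the form
$C|\ln\s_j|^C\s_j^{\ka/2}\le\eta$ needed below hold for all $j\ge j_0$, even after
summation over these $j$. The number $\varepsilon_0$ is chosen last.

We use the analytic smoothing of Jackson, Moser and Zehnder (see \cite{S}).
For $0<\s\le1$ there are entire functions $f^\s$, obtained from $f$ by convolution,
which tend to $f$ in $C^3$ as $\s\to0$. For $|\alpha|\le3$ and $\s'\le\s$ they satisfy
\begin{align*}
|\partial^\alpha f^\s|&\le C\|f\|_{C^r}&&\hbox{for }|{\rm Im}(x,x')|<\s,\\
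|\partial^\alpha(f^\s-f^{\s'})|&\le C\|f\|_{C^r}\,\s^{r-|\alpha|}
&&\hbox{for }|{\rm Im}(x,x')|<\s'.
\end{align*}
Put $f_j=0$ for $j\le j_0$ and $f_{j+1}=f^{2\s_j}$ for $j\ge j_0$. Let
$$
h_j=L(x'-x)+f_j,\qquad \Delta_j=f_{j+1}-f_j .
$$
If $\varepsilon_0$ is small enough, then for $j\ge j_0$, $|\alpha|\le3$ and
$|{\rm Im}(x,x')|<2\s_j$,
\begin{equation}\label{smooth}
|\partial^\alpha f_{j+1}|\le\eta,\qquad |\partial^\alpha\Delta_j|\le\s_j^{r-|\alpha|}.
\end{equation}

The {\it cubes of generation} $j$ are the sets $\ell_j(k+[0,1)^d)$, $k\in\Z^d$.
Each of them is the union of $Q^d$ cubes of generation $j+1$, its children.
We construct families $\cI_j$ of cubes of generation $j$. Each $I\in\cI_j$ carries
a frequency $\om_I\in I\cap\cD$ and a diffeomorphism $u_I$, and we write
$$
g_I=g(u_I,\om_I),\qquad M_I=M(h_j,u_I,\om_I).
$$
For $j\le j_0$, $\cI_j$ consists of all the cubes which meet $\cD$. For these
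cubes $\om_I\in I\cap\cD$ is arbitrary and $u_I=\id$, so that $g_I=R_{\om_I}$,
$M_I=\Id$ and $\zeta(h_j,u_I,\om_I)=0$.

For $I\in\cI_j$ and $m\ge\max\{j,j_0\}$, we measure the effect on $I$ of the term
$\Delta_m$, which is still to be added, by
$$
\phi_{m,I}(x)=\Delta_m(x,g_I(x)),\qquad n_m(I)=N_{\ell_j}(\phi_{m,I},g_I).
$$

\begin{definition}
Let $m\ge j_0$. A cube $I\in\cI_m$ is good if, for every $0\le i\le m$, the cube
$I'\in\cI_i$ which contains $I$ satisfies
\begin{equation}\label{good}
n_m(I')^2\le\s_m^{2r-1-2\ka}\,\ell_i .
\end{equation}
The family $\cI_{m+1}$ consists of those children of good cubes which meet $\cD$.
\end{definition}

We shall define $\om_I$ and $u_I$ so that the following properties hold for all
$j\ge j_0$, all $I\in\cI_j$ and all children $J\in\cI_{j+1}$ of $I$:
\begin{itemize}
\item[(P1)] $(h_j,u_I)$ is $(\s_j,\eta)$-admissible and
$\|\zeta(h_j,u_I,\om_I)\|_{\s_j}\le\ell_j\s_j^{2\ka}$;
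\item[(P2)] $\|u_J-u_I\|_{\s_{j+1}}+\|Du_J-Du_I\|_{\s_{j+1}}+\|M_J-M_I\|_0\le\s_j^\ka$;
\item[(P3)] $\|g_J-g_I-M_I(\om_J-\om_I)\|_0\le\ell_j\s_j^\ka$.
\end{itemize}
For $j<j_0$ the left hand sides in (P2) and (P3) vanish.

We note two consequences. For $\om\in J$ we have
$$
\|u_I\circ R_\om\circ u_I^{-1}-g_I-(\om-\om_I)\|_0\le\eta\ell_j .
$$
Together with (P3), (\ref{near}), $C_0\eta\le1/Q$ and $\s_{j_0}^\ka\le1/Q$, this gives,
in every generation,
\begin{equation}\label{close}
\|g_J-g_I\|_0\le3\ell_j,\qquad
\|g_J-u_I\circ R_\om\circ u_I^{-1}\|_0\le4\ell_{j+1}\quad\forall\om\in J .
\end{equation}
The second inequality is the essential one. It says that the dynamics of all the
children are rotations in the single coordinate $u_I$, up to the precision of the
{\it next} generation.

\begin{lemma}\label{lem:good}
Assume that the families are constructed up to generation $m\ge j_0$, and that
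(P1)--(P3) hold for them. If $I\in\cI_m$ is good, then
$$
\|\zeta(\Delta_m,u_I,\om_I)\|_{2\s_{m+1}}\le\ell_m\s_m^{2\ka}.
$$
\end{lemma}

\begin{pf}
Write $\s=\s_m$ and $\om=\om_I$. We use (\ref{zeta}) for the function $\Delta_m$,
so that $G=\phi_{m,I}\circ u_I$. By (\ref{smooth}), $\|G\|_\s\le\s^r$ and
$\|\beta\|_\s\le C\s^{r-1}$. We first claim that
\begin{equation}\label{allscales}
N_{\ell_i}(G,R_\om)\le C\s^{r-\frac12-\ka}\ell_i^{1/2},\qquad 0\le i\le m .
\end{equation}
If $\ell_i\ge\s$ this follows from $\|G\|_0\le\s^r$. Let $\ell_i<\s$, and let
$I'\in\cI_i$ contain $I$. By (\ref{close}), $\|g_I-g_{I'}\|_0\le6\ell_i$. Hence
$$
\|\phi_{m,I}-\phi_{m,I'}\|_0\le C\s^{r-1}\ell_i\le C\s^{r-\frac12}\ell_i^{1/2},
$$
and (\ref{allscales}) follows from (\ref{good}) and Lemma \ref{lem:N}$(ii)$, $(iii)$.

Now
\begin{equation}\label{sum}
\|\nabla\chi\|_{2\s_{m+1}}\le C\sum_{k\ne0}
\frac{|k|\,|\hat G_k|}{|k\cdot\om|_\T}\,e^{4\pi|k|\s/\rho}.
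\end{equation}
Let $K=\nu\s^{-1}|\ln\s|$. Since $|\hat G_k|\le\s^re^{-2\pi|k|\s}$ and $\rho\ge4$,
the terms with $|k|>K$ contribute at most
$$
C\s^r\sum_{|k|>K}|k|^{\tau+1}e^{-\pi|k|\s}\le C\s^r\s^{-\nu}e^{-K\s}=C\s^r .
$$
For $|k|\le K$ the exponential in (\ref{sum}) is at most $\s^{-\ka}$, by (\ref{rho}).
Moreover
$$
1\ge\frac{|k\cdot\om|_\T}{|k|}\ge\gamma K^{-\tau-1}>\ell_m ,
$$
because $\ell_m=\s^{\tau+1+3\ka}$ and $m\ge j_0$. So these $k$ are divided among the sets
$$
Z_i=\big\{0<|k|\le K\ :\ \ell_{i+1}<|k\cdot\om|_\T/|k|\le\ell_i\big\},
\qquad 0\le i<m .
$$
By Lemma \ref{lem:sd}$(i)$, $Z_i$ has at most $CK^{\tau+1}\ell_i$ elements. On $Z_i$
we have $W_k(\ell_i,\om)=1$. The Cauchy--Schwarz inequality, Lemma \ref{lem:N}$(i)$
and (\ref{allscales}) give
$$
\sum_{k\in Z_i}\frac{|k|\,|\hat G_k|}{|k\cdot\om|_\T}\le
\frac{C}{\ell_{i+1}}\big(K^{\tau+1}\ell_i\big)^{1/2}N_{\ell_i}(G,R_\om)
\le CK^{\frac{\tau+1}2}\s^{r-\frac12-\ka}.
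$$
There are $m\le C|\ln\s|$ such sets. Adding the contribution of $\beta$ and using
(\ref{par}), we obtain
$$
\|\zeta(\Delta_m,u_I,\om)\|_{2\s_{m+1}}\le C|\ln\s|^C\s^{r-1-\frac\tau2-2\ka}
\le C|\ln\s|^C\,\ell_m\s^{3\ka}.
$$
The lemma follows from the choice of $j_0$.
\end{pf}

\begin{lemma}\label{lem:tree}
The frequencies $\om_I$ and the diffeomorphisms $u_I$ can be chosen so that
(P1)--(P3) hold in all generations.
\end{lemma}

\begin{pf}
Property (P1) holds for $j=j_0$. Assume that the construction has reached
generation $j\ge j_0$. Let $I\in\cI_j$ be good, and let $J$ be a child of $I$ which
meets $\cD$. Choose any $\om_J\in J\cap\cD$. By (P1) and Lemma \ref{lem:good},
$$
\|\zeta(h_{j+1},u_I,\om_I)\|_{2\s_{j+1}}\le2\ell_j\s_j^{2\ka}\le\ell_j .
$$
We apply Lemma \ref{lem:newton} to $(h_{j+1},u_I)$, with $s=\s_{j+1}$,
$\ell=\ell_j$, $\om=\om_I$ and $\om_1=\om_J$. Here $\lambda=\rho^{\tau+1}\s_j^{3\ka}$.
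Let $u_J$ be the resulting diffeomorphism. By (\ref{smooth}),
$$
\|M(h_{j+1},u_I,\om_I)-M_I\|_0\le C\s_j^{r-2}\le C\s_j^{3\ka}.
$$
So (\ref{n1}) and (\ref{n3}) imply (P2) and (P3). By (\ref{n2}) the new error is at
most $C\ell_j\s_j^{3\ka}\le\ell_{j+1}\s_{j+1}^{2\ka}$. Finally $(h_{j+1},u_J)$ is
$(\s_{j+1},\eta)$-admissible, by (\ref{smooth}), by (P2) along the ancestors of $J$,
and because $\sum_{i\ge j_0}\s_i^\ka\le\eta$.
\end{pf}

It remains to show that few cubes are lost.

\begin{lemma}\label{lem:bad}
For $m\ge j_0$, the cubes of $\cI_m$ which are not good have total measure at most
$C(m+1)\s_m^\ka$.
\end{lemma}

\begin{pf}
Fix $m$, and write $\mu=\s_m^r$ and $K=1/\s_m$. For $0\le j\le m$ let
$$
S_j=\sum_{I\in\cI_j}\meas(I)\,n_m(I)^2 .
$$
Let $\cal V$ be the total measure of the cubes of $\cI_0$. Clearly $S_j\le{\cal V}\mu^2$.

Let $j<m$, let $J\in\cI_{j+1}$ be a child of $I$, and let $\om\in J$. By
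(\ref{smooth}) and (\ref{close}),
$\|\phi_{m,J}-\phi_{m,I}\|_0\le c_dK\ell_j\mu$. Lemma \ref{lem:N}$(iii)$, the second
inequality in (\ref{close}) and Lemma \ref{lem:N}$(ii)$ then give
$$
n_m(J)\le c_dN_{\ell_{j+1}}(\phi_{m,I}\circ u_I,R_\om)+c_dK\ell_j\mu .
$$
The function $\phi_{m,I}\circ u_I$ does not depend on $J$, and its gradient is
bounded by $c_dK\mu$. We square the last inequality, integrate it over $\om\in J$,
and sum over the children of $I$. By Lemma \ref{lem:av} with $\om_0=\om_I$, and by
Lemma \ref{lem:N}$(ii)$, we get after summing over $I$
\begin{equation}\label{rec}
S_{j+1}\le\frac{C_1}{Q}\,S_j+C_1{\cal V}(K\ell_j)^2\mu^2 ,
\end{equation}
where $C_1\ge1$ depends only on $d$. We deduce that
\begin{equation}\label{Sj}
S_j\le{\cal V}Q\,(2C_1)^jK\ell_j\,\mu^2,\qquad 0\le j\le m .
\end{equation}
Indeed, for $j=0$, and for the index $j+1$ when $K\ell_j\ge1$, this follows from the
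trivial bound ${\cal V}\mu^2$. When $K\ell_j<1$ we have $(K\ell_j)^2\le QK\ell_{j+1}$,
and (\ref{rec}) gives the inductive step.

By (\ref{rho}), $(2C_1)^j\le\rho^{m\ka}=\s_m^{-\ka}$. Thus
$S_i\le C\s_m^{2r-1-\ka}\ell_i$ for $i\le m$. By Chebyshev's inequality, the cubes of
$\cI_i$ which violate (\ref{good}) have total measure at most $C\s_m^\ka$.
We conclude by summing over $0\le i\le m$.
\end{pf}

\section{The invariant tori}

\begin{pfn}{Theorem \ref{thm:main}}
Let $\Omega_1$ be the set of those $\om\in\cD$ which lie, for every $j$, in a cube
$I_j(\om)\in\cI_j$. A point of $\cD\setminus\Omega_1$ belongs to a cube which is not
good. So Lemma \ref{lem:bad} and the choice of $j_0$ give
$\meas(\Omega\setminus\Omega_1)\le2\eta$.

Let $\om\in\Omega_1$ and $I_j=I_j(\om)$. Then $\om_{I_j}\to\om$. By (P2), $u_{I_j}$
converges in $C^1$ to a diffeomorphism $u_\om$ which is $\eta$-close to the identity
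in $C^1$. By (P1) the errors $\zeta$, and hence the errors $E$, tend to zero uniformly.
Since $f_j\to f$ in $C^3$, the sequences $u_\om(\theta+t\om)$ solve (\ref{EL}).

The torus ${\cal T}_\om$ is the graph $v=g_\om(x)-x$, where
$g_\om=u_\om\circ R_\om\circ u_\om^{-1}$. The form $\beta$ associated with
$(h,u_\om,\om)$ is the pull-back of the Liouville form by a parametrization of
${\cal T}_\om$. By (\ref{zeta}) it is a uniform limit of closed forms. Hence
${\cal T}_\om$ is Lagrangian.

We now estimate the measure of the union of the tori. For $I\in\cI_j$ put
$$
P_I(\om)=g_I+M_I(\om-\om_I).
$$
For $j\le j_0$ this is $R_\om$. If $J$ is a child of $I$ and $\om\in J$, then (P2)
and (P3) give $\|P_J(\om)-P_I(\om)\|_0\le2\ell_j\s_j^\ka$. Since
$P_{I_j}(\om)\to g_\om$, we get
\begin{equation}\label{pred}
\|g_\om-P_{I_j(\om)}(\om)\|_0\le C\ell_j\s_j^\ka,\qquad j\ge j_0-1 .
\end{equation}
Remove from $\Omega_1$ the points which, for some $j\ge j_0$, are within
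$\ell_j\s_j^{\ka/2}$ of the boundary of their cube of generation $j$. Their measure
is at most $C\sum_{j\ge j_0}\s_j^{\ka/2}\le\eta$. Let $\Omega_f$ be a compact subset
of what remains, with $\meas(\Omega\setminus\Omega_f)\le4\eta$.

Take $\om\ne\om'$ in $\Omega_f$, and let $j\ge j_0$ be the smallest index such that
$I_j(\om)\ne I_j(\om')$. Then $|\om-\om'|\ge\ell_j\s_j^{\ka/2}$. The affine maps
$P_{I_{j-1}(\om)}$ and $P_{I_{j-1}(\om')}$ coincide: either the cubes are equal, or
$j=j_0$. By (\ref{pred}) and (\ref{near}),
$$
\|g_\om-g_{\om'}-(\om-\om')\|_0\le
\big(C_0\eta+C\s_j^{\ka/2}\big)|\om-\om'|\le2C_0\eta\,|\om-\om'| .
$$
In particular $(x,\om)\mapsto g_\om(x)$ is continuous, so the union of the tori is
compact. For each $x$, the image of $\Omega_f$ under $\om\mapsto g_\om(x)-x$ has
measure at least $(1-2C_0\eta)^d\meas(\Omega_f)$. This image lies in the
$2\eta$-neighbourhood of $\Omega$, whose measure tends to $\meas(\Omega)$ as
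$\eta\to0$. By Fubini's theorem, the measure of the part of $\T^d\times\Omega$ not
covered by the tori is bounded by a quantity which tends to zero with $\eta$.
It suffices to take $\eta$ small in terms of $\delta$.
\end{pfn}

\section{The destruction result and the optimal exponent}

We now make the Melnikov sum prevail over the kinetic term, on transitions slightly
shorter than the ergodization time. In this section
$h(x,x')=\frac12(x'-x)\cdot(x'-x)+V(x)$, and (\ref{EL}) becomes
\begin{equation}\label{std}
x_{t+1}-2x_t+x_{t-1}=\nabla V(x_t).
\end{equation}
Let $T\ge3$ and $i\ge0$ be integers. Consider the variation $\sin(\pi t/T)e_1$,
supported in the time interval $[iT,(i+1)T]$. Its kinetic term is at most $\pi^2/T$.
The second variation of the action along a minimizing orbit is non-negative. Hence
on such an orbit
\begin{equation}\label{second}
Y_i:=\sum_{iT<t<(i+1)T}\sin^2(\pi t/T)\,\partial_1^2V(x_t)\ge-\frac{\pi^2}{T}
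\qquad\forall i\ge0 .
\end{equation}

Fix a smooth function $b$ with compact support in $(-1,2)^d$, such that
$\partial_1^2b=1$ on $[0,1]^d$. Below, $c$, $C$ and $p$ are positive constants
depending only on $d$, $r$ and $b$. Choose $0<\ka<1$ with $r<2+\frac32(d-\ka)$.
For $A\ge1$ and a large integer $K$ put
$$
T=[K^{d-\ka}],\qquad \mu=AK^{-2}T^{-3/2},\qquad
V(x)=\mu\sum_{k\in\Z^d}\xi_k\,b(Kx-k).
$$
Here the $\xi_k$ are uniformly distributed signs, which depend only on $k$ mod
$K\Z^d$ and are otherwise independent. At each point at most $3^d$ bumps are active,
in the sense that their support contains the point. For every choice of the signs,
\begin{equation}\label{small}
\|V\|_{C^r}\le C\mu K^r\longrightarrow0\qquad\hbox{as }K\to\infty .
\end{equation}

We first study a model in which the potential is renewed at each step. Let
$V_1,V_2,\dots$ be independent copies of $V$. Given $(x_0,v)$, set
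$$
y_0=x_0,\qquad y_1=x_0+v,\qquad y_{t+1}-2y_t+y_{t-1}=\nabla V_t(y_t).
$$
Define $\widetilde Y_i$ as in (\ref{second}), with $\partial_1^2V_t(y_t)$ in place of
$\partial_1^2V(x_t)$.

\begin{lemma}\label{lem:model}
There are $A\ge1$ and $p>0$ such that, for all large $K$, all $(x_0,v)$, all integers
$B\ge1$ and all $W>0$:

$(i)$ the probability that $\widetilde Y_i\ge-\pi^2/T$ for all $0\le i<B$ is at most
$(1-p)^B$;

$(ii)$ the probability that $\max_{t\le BT}|y_t-x_0-tv|>W/K$ is at most $CAB^{3/2}/W$.
\end{lemma}

\begin{pf}
The point $y_t$ depends only on $V_1,\dots,V_{t-1}$. Hence $\nabla V_t(y_t)$ and
$\partial_1^2V_t(y_t)$ are martingale differences, bounded by $C\mu K$ and by
$C\mu K^2$ respectively. The conditional variance of the latter is at least
$\mu^2K^4$, by the choice of $b$.

$(i)$ Condition on $V_1,\dots,V_{iT}$ and write $Y=\widetilde Y_i$. Recall that
$\mu K^2\sqrt T=A/T$ and $\sum_{0<t<T}\sin^4(\pi t/T)=3T/8$. We obtain
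$$
\E Y=0,\qquad c\,(A/T)^2\le\E Y^2\le C(A/T)^2,\qquad \E Y^4\le C(A/T)^4,
$$
the last bound by Azuma's inequality. Let $Y_-=\max\{-Y,0\}$. By H\"older's inequality,
$$
\E Y_-=\tfrac12\E|Y|\ge\tfrac12(\E Y^2)^{3/2}(\E Y^4)^{-1/2}\ge2c'A/T ,
$$
with $c'>0$ independent of $A$. By the Paley--Zygmund inequality, $Y\le-c'A/T$ with
conditional probability at least some $p>0$. Choose $A$ with $c'A>\pi^2$, and apply
this to $i=0,\dots,B-1$ in turn.

$(ii)$ For $t\le BT$, the velocity $y_{t+1}-y_t-v=\sum_{s=1}^t\nabla V_s(y_s)$ has
expected norm at most $C\mu K\sqrt{BT}$. Hence the expectation of the maximum in
$(ii)$ is at most $C\mu K(BT)^{3/2}=CAB^{3/2}/K$. We conclude by Markov's inequality.
\end{pf}

\begin{pfn}{Theorem \ref{thm:opt}}
With $A$ and $p$ as in Lemma \ref{lem:model}, choose $B$ and then $W$ so that
$$
(1-p)^B+CAB^{3/2}/W\le\delta/2 .
$$
Call $v\in[0,1]^d$ non-recurrent if
$$
{\rm dist}(tv,\Z^d)\ge(2W+3)/K\qquad\hbox{for }1\le t\le BT .
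$$
The other velocities have measure at most $BT\big((4W+6)/K\big)^d$. Since
$T\le K^{d-\ka}$, this is less than $\delta/2$ for large $K$.

Fix $x_0$ and a non-recurrent $v$. Let $x_t$ solve (\ref{std}) with $x_1=x_0+v$.
Suppose that $t\le BT$ and that $|x_s-x_0-sv|\le W/K$ for all $s\le t$. Then
$x_1,\dots,x_t$ have mutual distances at least $3/K$ in $\T^d$, so no bump is active
at two of them. Now $x_1,\dots,x_t$ are determined by the signs active at
$x_1,\dots,x_{t-1}$. Conditionally on these signs, those active at $x_t$ are
therefore still independent and uniformly distributed.

It follows that the processes $(x_t,\nabla V(x_t),\partial_1^2V(x_t))$ and
$(y_t,\nabla V_t(y_t),\partial_1^2V_t(y_t))$ have the same law, when each is stopped
at time $BT$ or just before its position first leaves the tube of radius $W/K$ around
$x_0+tv$. By Lemma \ref{lem:model}, the probability that (\ref{second}) holds for all
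$0\le i<B$ is at most $\delta/2$.

By Fubini's theorem, the expected measure of the set of $(x_0,v)\in\T^d\times[0,1]^d$
whose orbit satisfies these $B$ inequalities is at most $\delta$. So this measure is
at most $\delta$ for some choice of the signs. The set contains the initial data of
all minimizing orbits, and $\|V\|_{C^r}\le\delta$ for large $K$ by (\ref{small}).
\end{pfn}

\section{Appendix}

\begin{pfn}{Lemma \ref{lem:newton}}
We start on the strip of width $2s$. We reduce the width by $s/100$ at each Cauchy
estimate, at each use of Lemma \ref{lem:sd}$(ii)$, and at each composition with, or
inversion of, a map which is $O(\lambda s)$-close to a real translation. All the
estimates below then hold on strips wider than $s$. Note that $\ell/s\le\lambda$.
\\[1mm]
\indent
{\it Step 1: an expansion.} For a diffeomorphism $\Gamma$ put
$$
{\cal E}_\Lambda(\Gamma)(\theta)=\partial_1\Lambda(\theta,\Gamma(\theta))
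+\partial_2\Lambda(\Gamma^{-1}(\theta),\theta),
$$
so that $E={\cal E}_\Lambda(R_\om)$. The mixed derivative $\partial_1\partial_2\Lambda$
involves only first derivatives of $u$. It is therefore bounded by $C$ for
$\theta,\theta'$ in the strip and $|\theta'-\theta-\om|<s$, and its derivatives are
$O(1/s)$ by the Cauchy estimates. If $y$ is periodic and $y=O(\ell)$, then
$Dy=O(\ell/s)$ and
$$
(R_\om+y)^{-1}=R_{-\om}-y^-+O(\ell^2/s).
$$
In the first term of ${\cal E}_\Lambda$ only the second argument moves, and in the
second term only the first one. So Taylor's formula involves only
$\partial_1\partial_2\Lambda$ and its derivatives, and it gives
\begin{equation}\label{exp}
{\cal E}_\Lambda(R_\om+y)={\cal E}_\Lambda(R_\om)-ay+(a^{\rm T}y)^-+O(\ell^2/s).
\end{equation}

{\it Step 2: correction of the dynamics.} By (\ref{near}), $a$ and
$\langle a^{-1}\rangle$ have bounded inverses. Let $\zeta=\zeta(h,u,\om)$ and
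$z=a^{-1}(\zeta+c)$, where $c\in\R^d$ is determined by $\langle z\rangle=\om_1-\om$. Then
\begin{equation}\label{z}
z=a^{-1}\langle a^{-1}\rangle^{-1}(\om_1-\om)+O(\|\zeta\|_{2s})=O(\ell).
\end{equation}
We have $az-(az)^-=\zeta-\zeta^-=E$. By (\ref{curl}), $a-a^{\rm T}=O(\ell/s)$.
Hence, by (\ref{exp}), the map $\Gamma=R_\om+z$ satisfies
\begin{equation}\label{EG}
{\cal E}_\Lambda(\Gamma)=O(\ell^2/s).
\end{equation}

{\it Step 3: conjugation.} Let $w$ be the zero mean solution of
$w(\theta+\om_1)-w(\theta)=z(\theta)-\langle z\rangle$. By Lemma \ref{lem:sd},
$w=O(\ell s^{-\tau})=O(\lambda s)$ and $Dw=O(\lambda)$. Put
$$
\psi=\id+w,\qquad u_1=u\circ\psi .
$$
Since $D^2u=O(1/s)$, we have $u_1-u=O(\lambda s)$ and $Du_1-Du=O(\lambda)$.
By construction,
\begin{equation}\label{psi}
\psi(\theta+\om_1)=\psi(\theta)+\om+z(\theta).
\end{equation}
On the other hand $\Gamma(\psi(\theta))=\psi(\theta)+\om+z(\psi(\theta))$, and
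$z\circ\psi-z=O(\ell\lambda)$. Therefore
$$
\psi^{-1}\circ\Gamma\circ\psi=R_{\om_1}+e,\qquad e=O(\ell\lambda).
$$

{\it Step 4: the new error.} Let $\Lambda_1,a_1,E_1$ be the objects associated with
$(h,u_1,\om_1)$. Thus $\Lambda_1(\theta,\theta')=\Lambda(\psi(\theta),\psi(\theta'))$.
By the chain rule and (\ref{EG}),
\begin{equation}\label{E1}
{\cal E}_{\Lambda_1}(R_{\om_1}+e)=D\psi^{\rm T}\,{\cal E}_\Lambda(\Gamma)\circ\psi
=O(\ell^2/s).
\end{equation}
By (\ref{psi}), $\psi(\theta+\om_1)=\psi(\theta)+\om+O(\ell)$ and
$D\psi(\theta+\om_1)=D\psi(\theta)+O(\ell/s)$. Hence
$$
a_1=D\psi^{\rm T}\,(a\circ\psi)\,D\psi+O(\ell/s).
$$
It follows that $a_1-a_1^{\rm T}=O(\ell/s)$ and $a_1=a+O(\lambda)$. We apply
(\ref{exp}) to $\Lambda_1$, $\om_1$ and $y=e$. Together with (\ref{E1}) this gives
$$
E_1=a_1e-(a_1e)(\cdot-\om_1)+F,\qquad F=O(\ell^2/s).
$$
Since $\langle E_1\rangle=0$, also $\langle F\rangle=0$. By Lemma \ref{lem:sd}$(ii)$,
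$$
\zeta(h,u_1,\om_1)=a_1e-\langle a_1e\rangle+O(\ell^2s^{-\tau-1})=O(\ell\lambda),
$$
which is (\ref{n2}).
\\[1mm]
\indent
{\it Step 5: the remaining estimates.} Write $M_1=M(h,u_1,\om_1)$. We have
$a_1=a+O(\lambda)$ and $Du_1(\cdot+\om_1)=(Du)^++O(\lambda)$, so that
$M_1\circ u_1=M\circ u+O(\lambda)$. By the Cauchy estimates,
$M\circ u_1=(M\circ u)\circ\psi=M\circ u+O(\lambda)$. Hence $M_1-M=O(\lambda)$ on
$\T^d$, which completes (\ref{n1}).

Finally, by (\ref{psi}),
$$
\psi\circ R_{\om_1}\circ\psi^{-1}=R_\om+z\circ\psi^{-1}=R_\om+z+O(\ell\lambda).
$$
Composing with $u$, and using $\ell^2/s\le\ell\lambda$, we get
$$
g(u_1,\om_1)\circ u=g\circ u+(Du)^+z+O(\ell\lambda).
$$
Now (\ref{n3}) follows from (\ref{z}) and the definition of $M$.
\end{pfn}

\end{document}
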